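\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheoremstyle{plainbold}{10pt}{10pt}{\normalfont}{}{\bfseries}{:}{.5em}{}
\theoremstyle{plainbold}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewenvironment{proof}[1][Proof]{\par\noindent{\bf #1:} }{\ $\blacksquare$\par\medskip}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\arrow}{\longrightarrow}
\newcommand{\cD}{\overline{\Delta}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

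\begin{document}

\begin{center}
{\LARGE\bf Complex submanifolds\\[2mm]
of formally complex Banach manifolds\\[4mm]}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small \hspace{0.1\linewidth}
\begin{minipage}[t]{0.78\linewidth}
{\bf Abstract}\\
A formally complex manifold is a smooth almost complex manifold with zero
Nijenhuis tensor. We prove that a formally complex Banach manifold has complex
submanifolds of every finite dimension, in every direction, and receives many
holomorphic maps from the ball of $c_0$. We also construct a complete formally
K\"ahler Hilbert manifold which has no complex submanifolds of finite positive
codimension. All holomorphic functions on its open subsets are locally constant.
\end{minipage}}

\tableofcontents

\section{Introduction}

Let $X$ be a smooth manifold, and $J$ an almost complex structure on $X$ with
vanishing Nijenhuis tensor. When $X$ is finite-dimensional, the
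Newlander--Nirenberg theorem (\cite{NN}) gives holomorphic coordinates on $X$.
This statement has two halves. There are enough holomorphic maps {\em into} $X$,
hence complex submanifolds of each dimension. There are also enough holomorphic
functions {\em on} $X$, hence complex submanifolds of each codimension. In finite
dimension the two halves are equivalent, by the inverse function theorem.

In infinite dimension holomorphic coordinates need not exist. This was shown by
L.~Lempert and C.~LeBrun for Fr\'echet manifolds, and by I.~Patyi for manifolds
modeled on a specially constructed Banach space. Patyi's manifold is fibered over
a holomorphic manifold, with fibers of complex dimension one, so that only one
coordinate is lost. One is led to ask how much of each half survives on a Banach
manifold, and, in particular, on a Hilbert manifold. To the best of our
knowledge, these questions are not answered in the literature (see Subsection
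\ref{history}).

We answer both. The first half survives on every Banach manifold: each
finite-dimensional complex subspace of a tangent space is tangent to a complex
submanifold (Corollary \ref{submanifolds}). More generally, any sequence of
tangent vectors is tangent to one holomorphic map from the unit ball of $c_0$
(Theorem \ref{polydisc}). For the proof we replace $X$ by a larger
infinite-dimensional manifold, the space of small holomorphic discs in $X$. This
space is again formally complex, and the construction can be repeated.

The second half can fail completely, even on a Hilbert manifold. We construct an
arbitrarily small formally integrable deformation of the complex structure on the
unit ball of $\ell^2$ which has no germs of complex submanifolds of finite
positive codimension (Theorem \ref{main}). It admits a complete formally
K\"ahler metric, and has no non-constant local holomorphic functions (Section
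\ref{geometry}).

\section{Banach manifolds and formally complex geometry}

We fix the terminology and recall what is known. An exposition of complex
geometry in infinite dimension can be found in \cite{L2}.

\subsection{Formally complex Banach manifolds}

Throughout, ``smooth'' means $C^\infty$ in the sense of Fr\'echet, and $D_a$
denotes the derivative in the direction $a$. Submanifolds are non-empty, have
closed complemented tangent spaces, and are not required to be closed.

\begin{definition}
An {\bf almost complex structure} on a smooth Banach manifold $X$ is a smooth
endomorphism $J$ of $TX$ with $J^2=-\Id$. Its {\bf Nijenhuis tensor} is given in
a chart by
\begin{equation}\label{nijenhuis}
N(a,b)=(D_{Ja}J)b-(D_{Jb}J)a-J(D_aJ)b+J(D_bJ)a.
\end{equation}
If $N=0$, we say that $J$ is {\bf formally integrable} and $(X,J)$ is
{\bf formally complex}.
\end{definition}

\begin{definition}
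A $C^1$-map of almost complex manifolds is {\bf holomorphic} if its differential
is complex linear. A $C^1$-submanifold is {\bf complex} if its tangent spaces are
$J$-invariant. The manifold $X$ is {\bf holomorphic} if it is locally
biholomorphic to open subsets of complex Banach spaces.
\end{definition}

\begin{remark}\label{natural}
Let $f:\;(X',J')\arrow (X,J)$ be a holomorphic map of class $C^2$.
Differentiating $df\circ J'=J\circ df$ and using the symmetry of $D^2f$, one
obtains
\[ df(N'(a,b))=N(df(a),df(b)). \]
In particular, a smooth complex submanifold of a formally complex manifold is
formally complex.
\end{remark}

\begin{definition}
A formally complex Hilbert manifold with a $J$-invariant Riemannian metric $g$ is
{\bf formally K\"ahler} if the 2-form $g(J\cdot,\cdot)$ is closed. We require
that $g$ induce the Hilbert topology on each tangent space.
\end{definition}

\subsection{The Newlander--Nirenberg problem in infinite dimension}
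\label{history}

A {\em real analytic} formally integrable structure on a Banach manifold is
holomorphic (\cite{Pe}, \cite{Be}). The first smooth counterexamples were
Fr\'echet manifolds: Brylinski's space of knots in a Riemannian threefold
(\cite{Br}) is formally K\"ahler, but not holomorphic (\cite{L1}; see also
\cite{LB}).

For Banach manifolds, the problem is tied to the equation $\dbar u=f$. Lempert
solved it locally on $\ell^1$ (\cite{L3}). G.~Coeur\'e found a closed
$(0,1)$-form of class $C^1$ on $\ell^2$ which is not locally exact (see
\cite{Ma}), and similar forms of finite smoothness exist on $\ell^p$
(\cite{L3}). Patyi (\cite{Pa}) obtained a smooth example on an $\ell^1$-sum of
spaces $\ell^p$ with growing $p$. He used this form to twist the complex
structure on the product of the ball with $\C$, and obtained a formally complex
Banach manifold which is not holomorphic. The projection of this manifold to the
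ball is holomorphic, so it has many holomorphic functions and complex
hypersurfaces. We know of no earlier smooth counterexample modeled on a Hilbert
space.

In the positive direction, small holomorphic {\em curves} exist for any almost
complex structure. This is due to A.~Nijenhuis and W.~Woolf (\cite{NW}); discs in
Hilbert spaces were studied in \cite{ST}.

Our proofs borrow the following ideas. Solving the Cauchy--Riemann equations on a
polydisc one variable at a time goes back to \cite{NN} and \cite{NW}. Spaces of
maps and of knots inherit formal integrability from the target; see \cite{L2},
and \cite{L1}, \cite[Section 4.1]{Ve} for knots in CR-manifolds. The twist in
Subsection \ref{shears} is the one used by Patyi. Superposing infinitely many
perturbations to destroy all solutions is the method of L.~Nirenberg (\cite{Ni})
and of H.~Jacobowitz and F.~Tr\`eves (\cite{JT}) in CR-geometry. Finally, Lemma
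\ref{small} is related to the observation of A.~Nemirovskii and S.~Semenov
(\cite{NS}) that uniformly smooth functions on a Hilbert ball can be far from
polynomials.

\section{The space of holomorphic discs}

\subsection{H\"older maps from a disc}

Let $\Delta\subset\C$ be the unit disc, with coordinate $\zeta=x+iy$. Fix an
integer $r\geq 1$ and $\alpha\in(0,1)$. For a Banach space $E$, we write
$C^{r,\alpha}(E)$ for the H\"older space of maps $\cD\arrow E$. We need two
standard facts.

\begin{claim}\label{composition}
Let $U\subset E$ be open, and $f:\;U\arrow E'$ a smooth map to a Banach space.
Then $\gamma\mapsto f\circ\gamma$ is a smooth map from the open set
$\{\gamma\in C^{r,\alpha}(E)\ |\ \gamma(\cD)\subset U\}$ to $C^{r,\alpha}(E')$.
Its differential is computed pointwise.
\end{claim}

\begin{proof}
The set $\gamma(\cD)$ is compact. Hence any finite number of derivatives of $f$
are bounded on some $\epsilon$-neighbourhood of it. The claim now follows from
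Taylor's formula, since bounded multilinear maps act continuously on H\"older
spaces.
\end{proof}

\begin{claim}\label{cauchy}
For a complex Banach space $E$, the operator
$\partial/\partial\bar\zeta:\;C^{r,\alpha}(E)\arrow C^{r-1,\alpha}(E)$ has a
bounded right inverse.
\end{claim}

\begin{proof}
The right inverse is the Cauchy--Green transform
\[ Tf(\zeta)=\frac1\pi\int_\Delta\frac{f(\tau)}{\zeta-\tau}\,dA(\tau). \]
For $E=\C$ it is bounded from $C^{r-1,\alpha}$ to $C^{r,\alpha}$
(\cite[Chapter 1]{Vek}). It commutes with linear functionals. A map to $E$ is of
class $C^{r,\alpha}$ if and only if its compositions with functionals of norm 1
are bounded in $C^{r,\alpha}(\C)$, and this bound is an equivalent norm. The
general case follows.
\end{proof}

\subsection{Formal integrability of the space of discs}

Let $(X,J)$ be an almost complex Banach manifold, and $p\in X$. Choose a chart
identifying a neighbourhood of $p$ with an open subset $U$ of a Banach space $E$,
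with $p=0$. After passing to an equivalent norm, $J(0)$ makes $E$ a complex
Banach space. Let ${\cal U}\subset C^{r,\alpha}(E)$ be the set of maps with
values in $U$. A map $\gamma\in{\cal U}$ is holomorphic if and only if
\[ P(\gamma):=\gamma_y-J(\gamma)\gamma_x=0. \]
By Claim \ref{composition}, $P:\;{\cal U}\arrow C^{r-1,\alpha}(E)$ is smooth.

\begin{lemma}\label{discs}
The holomorphic discs close to the constant disc $p$ form a smooth submanifold
$\Disc_p(X)\subset{\cal U}$. The map
$\gamma\mapsto(\gamma(0),\gamma_x(0))$ is a submersion from $\Disc_p(X)$ to
$E\times E$.
\end{lemma}

\begin{proof}
Consider the map $\Theta(\gamma)=(P(\gamma),\gamma(0),\gamma_x(0))$. Its
differential at $0$ is
\[ \xi\mapsto\left(-2i\,\frac{\partial\xi}{\partial\bar\zeta},\ \xi(0),\
\xi_x(0)\right). \]
This operator has a bounded right inverse: solve for the first component using
Claim \ref{cauchy}, and adjust the other two by adding a function $a+\zeta b$. By
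the implicit function theorem, $\Theta$ is a submersion on a neighbourhood of
$0$. We take for $\Disc_p(X)$ the zero set of $P$ in this neighbourhood.
\end{proof}

The set ${\cal U}$ carries the almost complex structure
\[ ({\mathbf J}_\gamma\xi)(\zeta):=J(\gamma(\zeta))\,\xi(\zeta), \]
which is smooth by Claim \ref{composition}. The evaluation maps
$\ev_\zeta(\gamma)=\gamma(\zeta)$ are holomorphic.

\begin{proposition}\label{inherit}
Suppose that $X$ is formally complex. Then $\Disc_p(X)$ is a complex submanifold
of $({\cal U},{\mathbf J})$, and it is formally complex.
\end{proposition}

\begin{proof}
The tangent space to $\Disc_p(X)$ at $\gamma$ is the kernel of the operator
\[ L\xi=\xi_y-J\xi_x-(D_\xi J)\gamma_x, \]
where $J$ and its derivatives are taken along $\gamma$. We have
\begin{align*}
L(J\xi)&=(D_{\gamma_y}J)\xi+J\xi_y-J(D_{\gamma_x}J)\xi+\xi_x
-(D_{J\xi}J)\gamma_x,\\
JL\xi&=J\xi_y+\xi_x-J(D_\xi J)\gamma_x.
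\end{align*}
Since $\gamma_y=J\gamma_x$, comparing with \eqref{nijenhuis} gives
\[ L(J\xi)-JL\xi=N(\gamma_x,\xi)=0. \]
Therefore, $\ker L$ is ${\mathbf J}$-invariant.

The derivatives of ${\mathbf J}$ are computed pointwise. By \eqref{nijenhuis},
the Nijenhuis tensor of ${\mathbf J}$ on $\xi,\eta$ is the function
$\zeta\mapsto N(\xi(\zeta),\eta(\zeta))$, which is zero. It remains to apply
Remark \ref{natural}.
\end{proof}

\subsection{Holomorphic polydiscs}

Denote by $\Delta^\infty$ the open unit ball in the complex Banach space $c_0$ of
sequences converging to zero, and by $e_1,e_2,\dots$ the standard basis of $c_0$.

\begin{theorem}\label{polydisc}
Let $X$ be a formally complex Banach manifold, $p\in X$, and $v_1,v_2,\dots$ any
sequence in $T_pX$. Then for each finite $r\geq1$ there exist numbers
$\epsilon_k>0$ and a holomorphic map $F:\;\Delta^\infty\arrow X$ of class $C^r$
such that $F(0)=p$ and $dF(0)e_k=\epsilon_kv_k$ for all $k$.
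\end{theorem}

\begin{proof}
We may assume that $X$ is an open subset of a Banach space $E$, that $p=0$, and
that $X$ contains the closed ball of radius $\delta$ around $0$.

{\bf Step 1: the tower of disc spaces.} Let $X_0=X$, $p_0=p$. Suppose that a
formally complex Banach manifold $X_{k-1}$ and a point $p_{k-1}\in X_{k-1}$ are
given. Put
\[ X_k:=\Disc_{p_{k-1}}(X_{k-1}). \]
It is formally complex by Proposition \ref{inherit}. The point $p_k\in X_k$ will
be chosen in Step 2.

A point of $X_k$ determines a map from the closed polydisc $\cD^k$ to $X$.
Namely, let $\iota_0$ be the inclusion $X\subset E$, and define
$\iota_k:\;X_k\arrow C^r(\cD^k,E)$ by
\[ \iota_k(\gamma)(z_1,\dots,z_k):=\iota_{k-1}(\gamma(z_k))(z_1,\dots,z_{k-1}). \]
The following statements hold by induction on $k$.
\begin{itemize}
\item[(a)] The map $\iota_k$ is smooth. Indeed, composition with $\iota_{k-1}$ is
smooth by Claim \ref{composition}, and the natural linear map from
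$C^r(\cD,C^r(\cD^{k-1},E))$ to $C^r(\cD^k,E)$ is bounded.
\item[(b)] For each $z\in\cD^k$, the map $\gamma\mapsto\iota_k(\gamma)(z)$ from
$X_k$ to $X$ is holomorphic, being a composition of evaluation maps. For $z=0$ it
is a submersion, by Lemma \ref{discs}.
\item[(c)] For each $\gamma\in X_k$, the map $\iota_k(\gamma):\;\Delta^k\arrow X$
is holomorphic. It is holomorphic in $z_1,\dots,z_{k-1}$ by (c) for $k-1$. It is
holomorphic in $z_k$ by (b) for $k-1$, because $\gamma$ is holomorphic.
\end{itemize}

{\bf Step 2: the choice of base points.} Write $F_k:=\iota_k(p_k)$, and suppose
that $F_{k-1}(0)=p$. By (b), the vector $v_k$ lifts to a vector
$\tilde v_k\in T_{p_{k-1}}X_{k-1}$ under the evaluation at the origin. By Lemma
\ref{discs}, for all small $\epsilon_k>0$ there is a disc $p_k\in X_k$ with
\[ p_k(0)=p_{k-1},\qquad (p_k)_x(0)=\epsilon_k\tilde v_k, \]
which converges to the constant disc as $\epsilon_k\to0$. Then
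\[ F_k(z_1,\dots,z_{k-1},0)=F_{k-1}(z_1,\dots,z_{k-1}),\qquad
dF_k(0)e_k=\epsilon_kv_k. \]

We consider $F_k$ as a map on $\Delta^\infty$ depending on the first $k$
coordinates. The image of the constant disc under $\iota_k$ is $F_{k-1}$. By (a),
we can choose $\epsilon_k$ so small that $F_k-F_{k-1}$ and its Fr\'echet
derivatives of order at most $r$ are bounded by $2^{-k}\delta$ on
$\Delta^\infty$.

{\bf Step 3: the limit.} The maps $F_k$ converge uniformly, with $r$ derivatives,
to a $C^r$-map $F$. It takes values in the closed $\delta$-ball, hence in $X$.
The equation $dF_k\circ i=J(F_k)\circ dF_k$ passes to the limit. Finally, $F$
coincides with $F_k$ on $\Delta^k$, which gives $dF(0)e_k=\epsilon_kv_k$.
\end{proof}

\begin{corollary}\label{submanifolds}
Let $X$ be a smooth almost complex Banach manifold, and $r\geq2$ an integer. The
following are equivalent.
\begin{itemize}
\item[(i)] $X$ is formally complex.
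\item[(ii)] For each $p\in X$ and each finite-dimensional complex subspace
$V\subset T_pX$, there is a holomorphic $C^r$-embedding of a ball in $\C^{\dim V}$
which passes through $p$ and is tangent to $V$ at $p$.
\end{itemize}
\end{corollary}

\begin{proof}
Assume (i), and apply Theorem \ref{polydisc} to a sequence starting with a basis
$v_1,\dots,v_k$ of $V$. The restriction of $F$ to $\Delta^k$ is an immersion at
$0$, hence an embedding near $0$. Conversely, any two vectors $a,b\in T_pX$ lie
in a finite-dimensional complex subspace, and (ii) gives $N(a,b)=0$ by Remark
\ref{natural}.
\end{proof}

\begin{remark}\label{dense}
If $T_pX$ is separable, one can take $v_k$ with dense span. Then $dF(0)$ has
dense image. In finite dimension this yields holomorphic charts, as in the
classical theorem. In infinite dimension it does not, as we are going to see.
\end{remark}

\section{A formally complex structure without complex hypersurfaces}

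\subsection{Almost holomorphic functions in high dimension}

We use the Euclidean norm on $\C^n$, a Hermitian product which is linear in the
first argument, and the operator norms on derivatives. For a function $u$, we
write $\dbar u(\xi)=\frac12(du(\xi)+i\,du(i\xi))$.

\begin{lemma}\label{small}
Let $s\geq0$ be an integer, $\delta>0$ and $0<R\leq1$. Then there exist $n$ and a
smooth function $u:\;\C^n\arrow\C$ with the following properties.
\begin{itemize}
\item[(i)] $u$ vanishes in a neighbourhood of $0$.
\item[(ii)] The derivatives of $\dbar u$ of orders $0,\dots,s$ are bounded by
$\delta$ on the unit ball.
\item[(iii)] There is no holomorphic function $h$ on the ball $\{|z|<R\}$ with
$|u-h|\leq1$ on this ball.
\end{itemize}
\end{lemma}

\begin{proof}
Put $m=s+4$ and $a=R/2$. Fix a smooth function $\chi$ on $\C$ which vanishes for
$|t|\leq1$ and equals 1 for $|t|\geq2$. For $0<\tau\leq a/2$, let
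\[ \phi_\tau(t):=t^m\chi(t/\tau)=\tau^m\phi_1(t/\tau). \]
The function $\partial\phi_\tau/\partial\bar t$ is supported in the annulus
$\tau\leq|t|\leq2\tau$. Its derivatives of order at most $s$ are bounded by
$C\tau^{m-1-s}=C\tau^3$, where $C$ depends only on $s$ and $\chi$.

Let $\mu=\tau^2/2$. For $n$ sufficiently large, there exist $M=n^m+1$ unit
vectors $w_1,\dots,w_M\in\C^n$ with
\[ |\langle w_j,w_l\rangle|\leq\mu\qquad(j\neq l). \]
Indeed, choose their coordinates to be independent random signs divided by
$\sqrt n$. By Hoeffding's inequality, the probability that some pair violates
this condition is at most $M^2e^{-n\mu^2/2}$, which tends to zero.

The space of homogeneous polynomials of degree $m$ on $\C^n$ has dimension less
than $M$. Therefore, there are numbers $c_j$, not all zero, such that
\begin{equation}\label{relation}
\sum_j c_jQ(w_j)=0
\end{equation}
for each such polynomial $Q$. Choose $\sigma_j$ with $|\sigma_j|=1$ and
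$c_j\sigma_j=|c_j|$, and set
\[ u(z):=2a^{-m}\sum_{j=1}^M\sigma_j\,\phi_\tau(\langle z,w_j\rangle). \]
This function vanishes for $|z|\leq\tau$, which gives (i).

To prove (ii), let $|z|\leq1$, and let $K$ be the number of indices with
$|\langle z,w_j\rangle|\geq\tau$. Multiply the corresponding $w_j$ by unit
scalars making these products positive, and denote their sum by $w$. Then
\[ K^2\tau^2\leq|\langle z,w\rangle|^2\leq|w|^2\leq K+K^2\mu, \]
hence $K\leq2\tau^{-2}$. Only these $K$ terms contribute to $\dbar u$ and its
derivatives at $z$. The derivatives in (ii) are thus bounded by $4Ca^{-m}\tau$,
independently of $n$. We take $\tau$ so small that this is less than $\delta$.

To prove (iii), consider the point $z=ae^{i\theta}w_j$. Since $a\geq2\tau$ and
$a\mu\leq\tau$, only the $j$-th term of $u$ is non-zero there, and
\[ u(ae^{i\theta}w_j)=2\sigma_je^{im\theta}. \]
Suppose that $|u-h|\leq1$, and let $Q$ be the part of degree $m$ of the Taylor
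series of $h$. Taking the $m$-th Fourier coefficient in $\theta$, we obtain
$|2\sigma_j-a^mQ(w_j)|\leq1$. Multiplying by $c_j$, summing, and using
\eqref{relation}, we find $2\sum|c_j|\leq\sum|c_j|$. This is impossible.
\end{proof}

\subsection{Shears of a Hilbert space}\label{shears}

Let $H=\ell^2$, with the orthonormal basis $e_1,e_2,\dots$, the open unit ball
$B$, and the standard complex structure $J_0\xi=i\xi$. For a diffeomorphism
$\Phi$ of $H$, the structure $\Phi^*J_0:=d\Phi^{-1}\circ J_0\circ d\Phi$ is
formally integrable.

\begin{definition}
Let $W\subset H$ be a finite-dimensional complex subspace, $\pi$ the orthogonal
projection to $W$, $e$ a unit vector orthogonal to $W$, and $u$ a smooth function
on $W$. The corresponding {\bf shear} is the diffeomorphism
\[ \Psi(y)=y+u(\pi y)\,e. \]
Its inverse is $y\mapsto y-u(\pi y)e$.
\end{definition}

\begin{claim}\label{twist}
At a point $y\in H$, one has
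\begin{equation}\label{twisteq}
(\Psi^*J_0)\xi=i\xi+2i\,\dbar u(\pi\xi)\,e,
\end{equation}
where $\dbar u$ is evaluated at $\pi y$.
\end{claim}

\begin{proof}
We have $d\Psi^{\pm1}(\xi)=\xi\pm du(\pi\xi)e$ and $\pi e=0$. Hence
$(\Psi^*J_0)\xi=i\xi+\big(i\,du(\pi\xi)-du(i\pi\xi)\big)e$.
\end{proof}

Formula \eqref{twisteq} involves only $\dbar u$. Thus a shear can be far from
holomorphic maps, while changing the complex structure very little.

\begin{remark}
Shearing along a fixed vector $e$ leaves the coordinates orthogonal to $e$
holomorphic. To destroy all holomorphic functions, we must shear along every
basis vector, including those on which the functions $u$ depend. One cannot
simply add up the corresponding terms \eqref{twisteq}: once the arguments of $u$
cease to be holomorphic, there is no reason for the sum to be formally
integrable. Instead, we compose the shears and pass to a limit of complex
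structures.
\end{remark}

\subsection{The limit complex structure}\label{limit}

Fix an integer $s\geq1$ and $\delta>0$. Choose a sequence $j(k)\leq k$, $k\geq1$,
which takes each positive integer value infinitely many times. We construct
finite-dimensional subspaces $V_k$, spanned by initial segments of the basis, and
diffeomorphisms $\Phi_k$ of $H$. Each $\Phi_k$ will be a product of a
diffeomorphism of $V_k$ and the identity of $V_k^\bot$. We start with
$V_0=\C e_1$ and $\Phi_0=\Id$.

Suppose that $V_{k-1}$ and $\Phi_{k-1}$ are constructed, with
$\dim V_{k-1}\geq k$. Apply Lemma \ref{small} with $k+s$ derivatives, radius
$R=1/k$, and a bound $\delta_k$ to be specified. We obtain a function $u_k$ on
$\C^{n_k}$. Identify $\C^{n_k}$ with the span $W_k$ of the $n_k$ basis vectors
following those in $V_{k-1}$, and let $\pi_k$ be the orthogonal projection to
$W_k$. Put
\[ V_k:=V_{k-1}\oplus W_k,\qquad \Psi_k(y):=y+u_k(\pi_ky)\,e_{j(k)},\qquad
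\Phi_k:=\Psi_k\circ\Phi_{k-1}, \]
and $J_k:=\Phi_k^*J_0$.

Since $\pi_k\circ\Phi_{k-1}=\pi_k$, Claim \ref{twist} gives, at a point $x$,
\[ (J_k-J_{k-1})\xi=d\Phi_{k-1}(x)^{-1}\Big(2i\,\dbar u_k(\pi_k\xi)\,e_{j(k)}\Big), \]
with $\dbar u_k$ evaluated at $\pi_kx$. The operator $d\Phi_{k-1}(x)^{-1}$
depends only on the component of $x$ in the finite-dimensional space $V_{k-1}$.
Hence each of its derivatives is bounded on $B$, and the bounds do not depend on
$n_k$ or $u_k$. We can therefore choose $\delta_k$ in advance in such a way that
\begin{equation}\label{fast}
\|J_k-J_{k-1}\|_{C^{k+s}(B)}\leq2^{-k}\delta.
\end{equation}

\begin{proposition}\label{converge}
The sequence $J_k$ converges uniformly on $B$, with all derivatives, to a smooth
formally integrable almost complex structure $J$. All derivatives of $J$ are
bounded on $B$, and $\|J-J_0\|_{C^s(B)}\leq\delta$.
\end{proposition}

\begin{proof}
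Each $J_k$ has bounded derivatives on $B$, so the convergence and the bounds
follow from \eqref{fast}. The conditions $J^2=-\Id$ and $N=0$ are preserved under
$C^1$-limits, by \eqref{nijenhuis}.
\end{proof}

The structure $J$ can be computed exactly on certain finite-dimensional
subspaces. For $l\geq0$, denote by $J^{(l)}$ the push-forward of $J$ to
$\Phi_l(B)$.

\begin{lemma}\label{exact}
Let $k>l$, and let $y\in\Phi_l(B)$ lie in $V_l\oplus W_k$. Then
$J^{(l)}=\Psi_k^*J_0$ at $y$. If $y\in V_l$, then $J^{(l)}=J_0$ at $y$.
\end{lemma}

\begin{proof}
By construction,
\[ J^{(l)}=\lim_{q\to\infty}(\Psi_q\circ\dots\circ\Psi_{l+1})^*J_0. \]
By Lemma \ref{small} (i), the shear $\Psi_q$ is the identity in a neighbourhood
of any point of $\ker\pi_q$. For $l<q<k$, this applies to $y$. For $q>k$, it
applies to $\Psi_k(y)\in V_k$. Therefore, for each $q\geq k$, the germ of
$\Psi_q\circ\dots\circ\Psi_{l+1}$ at $y$ is equal to the germ of $\Psi_k$. If
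$y\in V_l$, this germ is the identity.
\end{proof}

\subsection{The proof of non-existence of complex submanifolds}

We can now prove the second of our two main results.

\begin{theorem}\label{main}
Let $B$ be the unit ball in $\ell^2$, $s\geq1$ an integer, and $\delta>0$. There
exists a smooth formally integrable almost complex structure $J$ on $B$, with
$\|J-J_0\|_{C^s(B)}\leq\delta$, such that $(B,J)$ contains no complex
$C^1$-submanifold of finite positive codimension.
\end{theorem}

\begin{proof}
Let $J$ be the structure from Proposition \ref{converge}, and suppose that
$Y\subset B$ is such a submanifold. The union $V_\infty$ of the spaces $V_k$ is
dense in $H$.

{\bf Step 1: $Y$ meets $V_\infty$.} Take any point of $Y$. Its tangent space has
a finite-dimensional complement $E_0\subset V_\infty$. Near this point, $Y$ is the
graph of a map from an open subset of $E_0^\bot$ to $E_0$. The intersection
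$V_\infty\cap E_0^\bot$ is dense in $E_0^\bot$, because it is the projection of
$V_\infty$. The point of the graph over any point of this intersection lies in
$V_\infty$. Thus there exist $l$ and $b\in Y\cap V_l$.

{\bf Step 2: writing $Y$ as a graph.} Let $b'=\Phi_l(b)\in V_l$ and
$Y'=\Phi_l(Y)$. By Lemma \ref{exact}, $T_{b'}Y'$ is a closed complex subspace of
$(H,J_0)$, of finite positive codimension. The images of the basis vectors span
the quotient $H/T_{b'}Y'$. Hence $T_{b'}Y'$ has a complement $E\neq0$ spanned
over $\C$ by basis vectors.

Increasing $l$ does not change the germ of $\Phi_l$ at $b$, so we may assume that
$E\subset V_l$. By the implicit function theorem, there are $R>0$ and a $C^1$-map
\[ g:\;\{z\in E^\bot\ |\ |z|<R\}\arrow E,\qquad |g|\leq1, \]
such that the points $b'+z+g(z)$ form an open subset of $Y'$.

{\bf Step 3: restriction to a distant block.} Fix a basis vector $e\in E$, and
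choose $k>l$ with $e_{j(k)}=e$ and $1/k\leq R$. Then $W_k\subset E^\bot$. For
$z\in W_k$, $|z|<1/k$, the point $y=b'+z+g(z)$ belongs to $V_l\oplus W_k$, and
$\pi_ky=z$. By Lemma \ref{exact} and Claim \ref{twist}, at this point
\[ J^{(l)}\xi=i\xi+2i\,\dbar u_k(\pi_k\xi)\,e. \]
This operator preserves $W_k\oplus E$. It also preserves $T_yY'$. Therefore, it
preserves their intersection, which consists of the vectors $\eta+dg(\eta)$ with
$\eta\in W_k$. The vector
\[ J^{(l)}(\eta+dg(\eta))=i\eta+i\,dg(\eta)+2i\,\dbar u_k(\eta)\,e \]
has $W_k$-component $i\eta$, so it must be equal to $i\eta+dg(i\eta)$. This means
that
\[ \dbar\big(g|_{W_k}\big)=-\dbar u_k\cdot e. \]
We obtain that $h:=u_k+\langle g,e\rangle$ is holomorphic on the ball of radius
$1/k$ in $W_k$. On this ball $|u_k-h|\leq1$, which contradicts Lemma \ref{small}
(iii).
\end{proof}

\section{The geometry of the example}\label{geometry}

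Throughout this section, $J$ is the structure constructed in Subsection
\ref{limit}.

\subsection{Holomorphic maps}

\begin{corollary}\label{functions}
Let $U\subset B$ be open and connected, and $f:\;(U,J)\arrow Z$ a holomorphic
map. Suppose that $Z$ is a finite-dimensional almost complex manifold, or a
holomorphic Banach manifold. Then $f$ is constant. In particular, all holomorphic
functions on $U$ are constant, and no open subset of $(B,J)$ is a holomorphic
manifold.
\end{corollary}

\begin{proof}
Let $Z$ be finite-dimensional, and suppose that the maximal real rank $d$ of $df$
is positive. Near a point where it is attained, compose $f$ with a local
projection to $\R^d$ in such a way that the composition $f_1$ is a submersion.
Then $\ker df_1=\ker df$ near this point, because one kernel contains the other
and the rank of $df$ is at most $d$. The level sets of $f_1$ are therefore
complex submanifolds of real codimension $d$, contradicting Theorem \ref{main}.

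If $Z$ is a holomorphic Banach manifold, we compose $f$ locally with a chart and
a complex linear functional, and apply the case $Z=\C$. This gives $df=0$.
\end{proof}

By Remark \ref{dense}, through each point of $(B,J)$ there passes a holomorphic
map from $\Delta^\infty$ whose differential at that point has dense image. The
next statement shows that this cannot be improved to a Fredholm differential, for
any choice of the source.

\begin{corollary}
Let $F$ be a holomorphic map from an open subset of a complex Banach space to
$(B,J)$. Then $dF$ is not a Fredholm operator at any point.
\end{corollary}

\begin{proof}
Suppose that $dF$ is Fredholm at some point. Choose a closed complex subspace
which meets $\ker dF$ trivially and has finite codimension, larger than
$\dim\ker dF$. Restrict $F$ to the parallel affine subspace through this point.
Near the point, the restriction is an embedding, and its image is a complex
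submanifold of finite positive codimension. This contradicts Theorem \ref{main}.
\end{proof}

\subsection{A complete formally K\"ahler metric}

In finite dimension, a complex manifold with a strictly plurisubharmonic
exhaustion function is Stein. Our example has a function of the same kind, which
is the potential of a complete metric.

\begin{proposition}
If $\delta$ is sufficiently small, then $(B,J)$ admits a complete formally
K\"ahler metric, with the potential $\lambda(x)=-\log(1-|x|^2)$.
\end{proposition}

\begin{proof}
For a smooth real function $\psi$ on $B$, let
$\omega_\psi:=-\frac14d(d\psi\circ J)$. This form is closed. The analogous form
for $J_k$ is $J_k$-invariant, as one sees in the holomorphic chart $\Phi_k$.
Since $J_k$ converges to $J$ in $C^1$, the form $\omega_\psi$ is $J$-invariant.

Let $\rho(x)=|x|^2$. For the standard structure one has
$\omega_\rho(\xi,J_0\xi)=|\xi|^2$. The first two derivatives of $\rho$ are
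bounded on $B$. Hence, for $\delta$ small,
\[ \tfrac12|\xi|^2\leq\omega_\rho(\xi,J\xi)\leq2|\xi|^2 \]
everywhere on $B$. Define $g(\xi,\eta):=\omega_\lambda(\xi,J\eta)$. Since
$d\lambda=d\rho/(1-\rho)$, we have
\[ g(\xi,\xi)=\frac{\omega_\rho(\xi,J\xi)}{1-\rho}
+\frac{d\rho(\xi)^2+d\rho(J\xi)^2}{4(1-\rho)^2}
\geq\frac12|\xi|^2+\frac14\,d\lambda(\xi)^2. \]
Thus $g$ is a formally K\"ahler metric, locally equivalent to the flat one. By
the last inequality, a Cauchy sequence for $g$ converges in the norm of $H$, and
$\lambda$ is bounded on it. Its limit therefore lies in $B$, and $g$ is complete.
\end{proof}

{\small
\begin{thebibliography}{Vek}

\bibitem[Be]{Be} D. Belti\c t\u a, {\em Integrability of analytic almost complex
structures on Banach manifolds}, Ann. Global Anal. Geom. 28 (2005), 59--73.

\bibitem[Br]{Br} J.-L. Brylinski, {\em Loop spaces, characteristic classes and
geometric quantization}, Progr. Math. 107, Birkh\"auser, 1993.

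\bibitem[JT]{JT} H. Jacobowitz, F. Tr\`eves, {\em Non-realizable CR structures},
Invent. Math. 66 (1982), 231--249.

\bibitem[LB]{LB} C. LeBrun, {\em A K\"ahler structure on the space of string
world-sheets}, Classical Quantum Gravity 10 (1993), L141--L148.

\bibitem[L1]{L1} L. Lempert, {\em Loop spaces as complex manifolds},
J. Differential Geom. 38 (1993), 519--543.

\bibitem[L2]{L2} L. Lempert, {\em The Dolbeault complex in infinite dimensions
I}, J. Amer. Math. Soc. 11 (1998), 485--520.

\bibitem[L3]{L3} L. Lempert, {\em The Dolbeault complex in infinite dimensions
II}, J. Amer. Math. Soc. 12 (1999), 775--793.

\bibitem[Ma]{Ma} P. Mazet, {\em Analytic sets in locally convex spaces},
North-Holland Math. Studies 89, 1984.

\bibitem[NS]{NS} A. S. Nemirovskii, S. M. Semenov, {\em On polynomial
approximation of functions on Hilbert space}, Math. USSR Sbornik 21 (1973),
255--277.

\bibitem[NN]{NN} A. Newlander, L. Nirenberg, {\em Complex analytic coordinates in
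almost complex manifolds}, Ann. of Math. 65 (1957), 391--404.

\bibitem[NW]{NW} A. Nijenhuis, W. B. Woolf, {\em Some integration problems in
almost-complex and complex manifolds}, Ann. of Math. 77 (1963), 424--489.

\bibitem[Ni]{Ni} L. Nirenberg, {\em On a question of Hans Lewy}, Russian Math.
Surveys 29 (1974), 251--262.

\bibitem[Pa]{Pa} I. Patyi, {\em On the $\dbar$-equation in a Banach space}, Bull.
Soc. Math. France 128 (2000), 391--406.

\bibitem[Pe]{Pe} J.-P. Penot, {\em Sur le th\'eor\`eme de Frobenius}, Bull. Soc.
Math. France 98 (1970), 47--80.

\bibitem[ST]{ST} A. Sukhov, A. Tumanov, {\em Pseudoholomorphic discs and
symplectic structures in Hilbert space}, Contemp. Math. 662 (2016), 23--49.

\bibitem[Vek]{Vek} I. N. Vekua, {\em Generalized analytic functions}, Pergamon
Press, 1962.

\bibitem[Ve]{Ve} M. Verbitsky, {\em A formally K\"ahler structure on a knot space
of a $G_2$-manifold}, Selecta Math. 18 (2012), 539--555.

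\end{thebibliography}
}

\end{document}
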